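\documentclass[a4paper,12pt]{article}

\usepackage[intlimits]{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{cite}

\newcommand{\pr}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\title{Generic uniqueness in the anisotropic inverse boundary value problem for the $p$-Laplace equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Calder\'on problem for the $p$-Laplace equation on a compact Riemannian manifold of dimension $n\geq3$, with $p\neq2,n$, and with measurements on an arbitrarily small piece of the boundary. We prove that for an open and dense set of smooth metrics these measurements determine the manifold up to isometry, among all smooth Riemannian manifolds. For every smooth metric they determine the region where a given solution has no critical points and which is connected to the measurement set. The main new tool is a Runge approximation theorem for $p$-harmonic functions on real-analytic manifolds.
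\end{abstract}

\section{Introduction}

Let $(M,g)$ be a smooth, compact, connected Riemannian manifold of dimension $n\geq3$, with nonempty boundary and with interior $M^\circ$. For $1<p<\infty$, $p\neq2$, we study the problem
\begin{equation}\label{eq}
\left\{\begin{array}{l}\dv_g(|du|_g^{p-2}\nabla_g u)=0,\\[5pt] u|_{\pr M}=f,\end{array}\right.
\end{equation}
with real valued $f$ and $u$. Solutions of the equation are called $p$-harmonic. We will use the following standard facts.

\begin{thm}[see \cite{Lie,Se,HKM}]\label{thm-forward}
If $f\in C^{1,\alpha}(\pr M)$, then \eqref{eq} has exactly one weak solution $u_f$. For some $\beta>0$, its $C^{1,\beta}(M)$ norm is bounded in terms of the $C^{1,\alpha}$ norm of $f$ and the $C^1$ norms of $g$ and $g^{-1}$. For equations with a bounded right hand side, a local $L^p$ bound on a solution gives a local $C^{1,\beta}$ bound, in the interior and at parts of the boundary where the solution vanishes. For $p$-harmonic functions in the interior, an $L^q$ bound with any $q>0$ suffices.
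\end{thm}

By compactness and uniqueness, $u_f\in C^1(M)$ depends continuously on $(f,g)\in C^{1,\alpha}\times C^1$. Given a nonempty, connected, open set $\Gamma\subset\pr M$, the local Dirichlet-to-Neumann map is
\begin{equation}
\Lambda_g(f)=\left.\left(|du_f|_g^{p-2}\pr_\nu u_f\,dS_g\right)\right|_\Gamma,\qquad f\in C_c^\infty(\Gamma),
\end{equation}
where $\nu$ is the outer unit normal. Its values are densities, so no knowledge of the boundary metric is presupposed. When $p\neq n$, every anisotropic energy $\int\gamma\,(a\nabla u\cdot\nabla u)^{p/2}dx$ is the $p$-energy of a metric. In particular, the weighted equation $\nabla\cdot(\gamma|\nabla u|^{p-2}\nabla u)=0$ corresponds to $g=\gamma^{2/(n-p)}dx^2$.

For $p=2$, recovering the medium from these data is the problem of Calder\'on \cite{Ca}. Smooth scalar conductivities were treated in \cite{SyUh} and \cite{Na}, and real-analytic metrics in \cite{LeeUh} and \cite{LaTaUh}. The case of smooth metrics was settled recently in \cite{OA}. That proof was simplified and extended in \cite{CFKU}.

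Here we ask whether $\Lambda_g$ determines $(M,g)$ when $p\neq2$. Throughout, $(\tilde M,\tilde g)$ is a second smooth, compact, connected Riemannian $n$-manifold whose boundary contains $\Gamma$ as an open subset. We call $(M,g)$ real-analytic if it is isometric to a smoothly bounded domain in a real-analytic Riemannian manifold. Our main result is the following.

\begin{thm}\label{thm-main}
Let $n\geq3$ and $p\neq2,n$. There is a set $\mathcal U$ of smooth metrics on $M$ which is open in the $C^1$ topology, is dense in the $C^\infty$ topology, contains all real-analytic metrics, and has the following property. If $g\in\mathcal U$ and $\Lambda_g=\Lambda_{\tilde g}$, then there is an isometry $\Phi:(M,g)\to(\tilde M,\tilde g)$ with $\Phi|_\Gamma=Id$.
\end{thm}

The second metric is not assumed to be generic or close to the first, and there are no conditions on the topology or the curvature of either manifold. The proof combines two results. The first holds for all smooth metrics.

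\begin{thm}\label{thm-noncritical}
Let $n\geq3$, $p\neq2,n$, and suppose that $\Lambda_g=\Lambda_{\tilde g}$. Let $u,\tilde u$ be the solutions with the same data $f\in C_c^\infty(\Gamma)$, and let $o\in\Gamma$ satisfy $du(o)\neq0$. Denote by $R\subset M$, $\tilde R\subset\tilde M$ the connected components of $\{du\neq0\}$, $\{d\tilde u\neq0\}$ that contain $o$. Then there is an isometry of $R$ onto $\tilde R$ which is the identity on $\Gamma$ near $o$.
\end{thm}

The second is a nonlinear Runge theorem. We write $\Delta_p$ for the operator in \eqref{eq}.

\begin{thm}\label{thm-runge}
Let $(M,g)$ be real-analytic and $p\neq2$. Let $K\subset M$ be compact, with $M^\circ\setminus K$ connected and $\Gamma\not\subset K$. Suppose $v\in W_0^{1,p}(M)$ is such that $\Delta_pv$ is a bounded function near $K$ and vanishes almost everywhere on $K$. Then there are $f_k\in C_c^\infty(\Gamma\setminus K)$ such that $u_{f_k}\to v$ and $du_{f_k}\to dv$ uniformly on $K$.
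\end{thm}

If $K\subset M^\circ$, this applies, after a cutoff, to every function that is $p$-harmonic near $K$.

The inverse problem for the $p$-Laplace equation was introduced by Salo and Zhong \cite{SaZh}, who recovered a scalar weight on the boundary. Brander \cite{Br} recovered its gradient there, and Guo, Kar and Salo \cite{GuKaSa} obtained interior results for ordered weights. C\^arstea and Feizmohammadi \cite{CaFe} proved uniqueness for smooth weights in the plane, and for a class of analytic weights in higher dimensions, by linearizing at a solution without critical points. Their paper is the starting point of this one. Lin and Lin \cite{LiLi} proved local rigidity for $n\geq3$. Qiu, Xu, Zhao and Zhou \cite{QXZZ} then proved uniqueness for all smooth scalar weights in $\R^n$ from data on the whole boundary; they report an independent proof by Colbrook. Surfaces are studied in \cite{Surf}. We know of no earlier global result for \eqref{eq} with smooth anisotropic coefficients and $n\geq3$. Runge approximation for the Euclidean $p$-Laplacian is due to Pellegrino and Teixeira \cite{PeTe}. We do not use their theorem, and we claim no novelty in the flat case.

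The proof of Theorem \ref{thm-noncritical} follows the strategy of \cite{CaFe} and \cite{QXZZ}. We linearize at $u$ and apply the local continuation theorem of \cite{OA}, in the form given in \cite{CFKU}. The main difficulty is then to reach all of $M$. No unique continuation theorem is available for \eqref{eq}. It is therefore not even clear that the solutions cannot all be constant on some open set, in which case the metric there would be invisible. The solutions without critical points of \cite{QXZZ} use a linear Carleman weight and data on the whole boundary, and we have neither.

We construct instead an approximate solution that grows exponentially across a given analytic hypersurface, with an exponentially small error. Where it is large, the medium conducts very well if $p>2$ and very poorly if $p<2$. This lets us impose on the hypersurface, from a fixed distance, any voltage in the first case and any current in the second. No Carleman estimate is needed for this step. Repeating it, we push sources out of $M$ through $\Gamma$, which gives Theorem \ref{thm-runge}.

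The set $\mathcal U$ is explicit. We call $g$ \emph{transparent} if there are a point $o\in\Gamma$, solutions $u_1,\dots,u_m$ with data in $C_c^\infty(\Gamma)$, and compact sets $K_1,\dots,K_m$ whose relative interiors cover $M$, such that for all $i,j$ (including $i=j$)
\begin{equation}\label{transparent}
\{o\}\cup(K_i\cap K_j)\ \text{ lies in one component of }\ \{du_i\neq0\}\cap\{du_j\neq0\}.
\end{equation}
We will take $\mathcal U$ to be the set of transparent metrics. We do not know whether every smooth metric is transparent, and we do not treat the inverse problem in the conformally invariant case $p=n$.

One consequence is that an isotropic medium can be recognized among all anisotropic ones.

\begin{cor}
Let $n\geq3$, $p\neq2,n$, and let $M\subset\R^n$ have connected boundary $\Gamma=\pr M$. The conclusion of Theorem \ref{thm-main} holds for $g=\gamma^{2/(n-p)}dx^2$, for every smooth $\gamma>0$.
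\end{cor}
\begin{proof}
By \cite[Proposition 2.1]{QXZZ}, the weighted equation has a smooth solution with no critical points in $M$. Hence \eqref{transparent} holds with $m=1$ and $K_1=M$.
\end{proof}

Section \ref{sec-lin} deals with the linearization. Theorems \ref{thm-noncritical}, \ref{thm-runge} and \ref{thm-main} are proved in sections \ref{sec-cont}, \ref{sec-runge} and \ref{sec-main}, respectively.

\section{Linearizing in the presence of critical points}\label{sec-lin}

In local coordinates we put
\begin{equation}
a=(\det g)^{1/p}g^{-1},\qquad |\xi|_a^2=a\xi\cdot\xi,\qquad J(x,\xi)=|\xi|_a^{p-2}a\xi.
\end{equation}
Then $J$ is a vector density, and from now on we regard $\Delta_pu=\dv J(x,du)$ as a density. We usually omit the argument $x$.

Fix $u=u_f$, $o$ and $R$ as in Theorem \ref{thm-noncritical}. On $\{du\neq0\}$ the solution is smooth, and $A=D_\xi J(du)$ is a smooth, symmetric, positive definite conductivity. We write $L=-\dv(A\,d\,\cdot)$. A direct computation gives
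\begin{equation}\label{algebra}
\begin{gathered}
A\,du=(p-1)J(du),\qquad A(du,du)=(p-1)|du|_a^p,\\
A=|du|_a^{p-2}a+(p-2)|du|_a^{-p}J(du)\otimes J(du).
\end{gathered}
\end{equation}
Thus $Lu=0$, and the values of $A$ and $du$ at a point determine $a$ there. Since $\det a=(\det g)^{n/p-1}$ and $p\neq n$, they also determine $g$. For a local diffeomorphism $\Phi$ between noncritical sets this means that
\begin{equation}\label{isometry}
\Phi^*\tilde A=A,\quad \tilde u\circ\Phi=u\quad\Longrightarrow\quad\Phi^*\tilde g=g.
\end{equation}

For $w\in W^{1,p}(M)$ let
\begin{equation}
Q(w)=\int_{\{du\neq0\}}A(dw,dw).
\end{equation}
If $p<2$, we set $Q(w)=+\infty$ unless $dw=0$ almost everywhere on $\{du=0\}$. Let $\mathcal D=\{w\in W^{1,p}_0(M):Q(w)<\infty\}$. For $\phi\in C_c^\infty(\Gamma\cap R)$, with a smooth extension $\hat\phi$ that has compact support in $R$, define
\begin{equation}
\lambda(\phi)=\inf\{Q(w):w\in\hat\phi+\mathcal D\}.
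\end{equation}
For scalar weights, the next two propositions have counterparts in \cite[Section 2]{QXZZ}.

\begin{prop}\label{prop-lin}
The quadratic form $\lambda$ is determined by $\Lambda_g$ and $f$.
\end{prop}
\begin{proof}
Let $F(\xi)=|\xi|_a^p/p$ and $E(f)=\int F(du_f)=p^{-1}\int_\Gamma f\Lambda_g(f)$. For $0<t\leq1$, the convex function
\begin{equation}
q_t(\eta)=t^{-2}\left[F(du+t\eta)-F(du)-tJ(du)\cdot\eta\right]
\end{equation}
is comparable to $(|du|+t|\eta|)^{p-2}|\eta|^2$. The equation for $u$ gives
\begin{equation}\label{quotient}
t^{-2}\Big[E(f+t\phi)-E(f)-t\int_\Gamma\phi\,\Lambda_g(f)\Big]=\min_{w\in\hat\phi+W_0^{1,p}}\int_M q_t(dw).
\end{equation}
We show that this tends to $\lambda(\phi)/2$ as $t\to0$. For $w\in\hat\phi+\mathcal D$, dominated convergence gives $\int q_t(dw)\to Q(w)/2$. This proves the upper bound.

Let $w_t$ be the minimizers in \eqref{quotient}, and let $t\to0$ along a sequence. If $p>2$, then $dw_t$ is bounded in the $L^2$ space on $\{du\neq0\}$ with weight $A$. A subsequence has a weak limit $\eta$, which lies in the closure of the convex set $d(\hat\phi+\mathcal D)$. If $p<2$, H\"older's inequality shows that $w_t$ is bounded in $W^{1,p}$, and we have $\int_{\{du=0\}}|dw_t|^p\leq Ct^{2-p}$. A subsequence then has a weak limit $w\in\hat\phi+W_0^{1,p}$, and $\eta=dw$ vanishes on $\{du=0\}$. In both cases $\int_{\{du\neq0\}}A(\eta,\eta)\geq\lambda(\phi)$.

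Let $\zeta$ be a bounded covector field with compact support in $\{du\neq0\}$. By convexity, $q_t(dw_t)\geq q_t(\zeta)+q_t'(\zeta)\cdot(dw_t-\zeta)$, so
\begin{equation}
\liminf\int q_t(dw_t)\geq\int A(\zeta,\eta)-\tfrac12A(\zeta,\zeta).
\end{equation}
The supremum over $\zeta$ is at least $\lambda(\phi)/2$.
\end{proof}

Suppose now that $\Lambda_g=\Lambda_{\tilde g}$. The solutions $u$ and $\tilde u$ have the same values and the same flux on $\Gamma$. Hence $d\tilde u(o)\neq0$, and $\lambda=\tilde\lambda$ on functions supported near $o$.

\begin{prop}\label{prop-boundary}
There are boundary charts of $M$ and $\tilde M$ at $o$, which agree on $\Gamma$, in which $A-\tilde A$ vanishes to infinite order on $\Gamma=\{x_n=0\}$.
\end{prop}
\begin{proof}
Let $D$ be a small smooth domain with $\bar D\subset R$, whose boundary contains a neighborhood $\Gamma_0$ of $o$ in $\Gamma$. Let $\phi$ be supported in a fixed compact subset of $\Gamma_0$. A minimizing sequence for $\lambda(\phi)$ is Cauchy for $Q$, so it converges in $H^1(D)$ to a solution $v$ of $Lv=0$. We have $v=\phi$ on $\Gamma_0$ and $\|v\|_{H^1(D)}\leq C\|\phi\|_{H^{1/2}}$. The conormal derivative of $v$ on $\Gamma_0$ is given by the polarization of $\lambda$.

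Let $v_D$ solve $Lv_D=0$ in $D$ with boundary value $\phi$, extended by zero, and let $\Lambda_D$ be the corresponding linear Dirichlet-to-Neumann map. Since $v-v_D=0$ on $\Gamma_0$, every derivative of $v-v_D$ near $o$ is bounded by a multiple of $\|\phi\|_{H^{1/2}}$. The same holds in $\tilde M$. After localization near $o$, the pseudodifferential operator $\Lambda_D-\Lambda_{\tilde D}$ therefore maps $H^{1/2}$ boundedly into every $H^k$. The two operators thus have the same full symbol there.

As $n\geq3$, we can write $A=(\det\hat g)^{1/2}\hat g^{-1}$ for a unique metric $\hat g$. By \cite[Proposition 1.3]{LeeUh}, the full symbol determines the Taylor series of $\hat g$ at the boundary, in boundary normal coordinates.
\end{proof}

In these charts let the manifolds be $\{x_n\geq0\}$. Take a small open ball $B$ centered at $o$, and put $B^-=B\cap\{x_n<0\}$ and $B^0=B\cap\{x_n=0\}$. Extend $A$ to a smooth positive definite conductivity on $\bar B$. By Proposition \ref{prop-boundary}, the same values on $B^-$ extend $\tilde A$ smoothly. We get connected manifolds without boundary
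\begin{equation}
R^+=R^\circ\cup B,\qquad\tilde R^+=\tilde R^\circ\cup B,
\end{equation}
where $R^\circ=R\cap M^\circ$.

Extend the elements of $\mathcal D$ by zero to $B^-$. Let $\mathcal H$ be the Hilbert space obtained by completing $\mathcal D+C_c^\infty(B)$ for the form $Q(w)+\int_{B^-}A(dw,dw)$. These functions vanish on the curved part of $\pr B^-$. Poincar\'e's inequality thus gives a continuous restriction map $\mathcal H\to H^1_{loc}(R^+)$. For a smooth density $s$ with compact support in $R^+$, let $Gs\in\mathcal H$ represent the functional $w\mapsto\int ws$. Then $G$ is symmetric and $LGs=s$ in $R^+$.

The kernel of $G$ satisfies $L_xG=L_yG=\delta$. Since $L_x+L_y$ is elliptic, $G(x,y)$ differs locally from the Dirichlet Green function of a ball by a smooth function. If $s$ is supported in $B^-$, then
\begin{equation}
\int s\,Gs=\sup_{\zeta\in C_c^\infty(B)}\Big[2\int s\zeta-\int_{B^-}A(d\zeta,d\zeta)-\lambda(\zeta|_{B^0})\Big].
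\end{equation}
The right hand side is the same for both manifolds, so
\begin{equation}\label{green}
G=\tilde G\quad\text{on }B^-\times B^-.
\end{equation}

\section{Proof of Theorem \ref{thm-noncritical}}\label{sec-cont}

\paragraph{The local step:} Let $U\subset\R^n$ be a small ball centered at $0$, and let $W\subset U$ be one open side of a smooth hypersurface through $0$. Let $L_j=-\dv(A_j\,d\,\cdot)$, $j=1,2$, have smooth, real, symmetric, positive definite coefficients near $\bar U$, with $A_1=A_2$ on $W$. We rely on the following result.

\begin{thm}[\mbox{\cite[Theorem 2.1(i)]{CFKU}}]\label{thm-cfku}
Let $n\geq3$, and suppose that $L_1$ and $L_2$ annihilate the coordinate functions. Let $G_0$ be the Dirichlet Green function of $L_1$ on a larger domain. Suppose that on $(W\times U)\cup(U\times W)$, off the diagonal, there is a function $F$ with
\begin{equation}
L_{1,x}F=L_{2,y}F=0,\qquad |F|\leq C|x-y|^{2-n},\qquad F=G_0\ \text{ for }y\in W.
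\end{equation}
Then $A_1=A_2$ near $0$.
\end{thm}

In the notation of \cite{CFKU}, this is the case $\omega_j=1$, $b_j=0$, $U_j=V_j=x$, $H=G_0-F$. Our kernels do not come from a Dirichlet problem on a smooth compact manifold, so we need a small adaptation. It uses the classical method of doubly orthogonal bases.

\begin{prop}\label{prop-local}
Let $G_j$ be symmetric kernels on $U\times U$ with $L_{j,x}G_j=\delta$, and suppose that $G_1=G_2$ on $W\times W$. Then there is a diffeomorphism $\Psi$ between neighborhoods of $0$, equal to the identity on $W$, with $\Psi^*A_2=A_1$.
\end{prop}
\begin{proof}
We first construct a neighborhood $U'$ of $0$ and a bounded linear map $T$, from solutions of $L_1v=0$ in $L^2(U)$ to solutions of $L_2v=0$ in $L^2(U')$, such that $Tv=v$ on $W\cap U'$.

Choose an open annulus $O\Subset U$ centered at $0$, a ball $O'\Subset O\cap W$, and a concentric ball $U_1$ whose closure lies in the hole of $\bar O$. Take $\chi\in C_c^\infty(U)$ equal to one on $U_1$, with $d\chi$ supported in a compact set $S\subset O$. Then $s=L_1(\chi v)$ is supported in $S$, we have $\|s\|_{L^2}\leq C\|v\|_{L^2(U)}$, and $v(y)=\int G_1(x,y)s(x)\,dx$ for $y\in U_1$.

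Consider the restriction map from solutions of $L_1e=0$ in $L^2(O)$ to $L^2(O')$. It is injective and bounded into every $H^k(O')$. Its singular values $\sigma_k>0$ therefore decay faster than any power of $k$. Let $e_k$ be the corresponding orthonormal basis of the solutions in $L^2(O)$, and put
\begin{equation}
c_k(y)=\sigma_k^{-2}\int_{O'}G_2(x,y)e_k(x)\,dx,\qquad y\in U_1.
\end{equation}
Then $L_2c_k=0$ and $|c_k|\leq C\sigma_k^{-1}$. For $y\in W\cap U_1$ we have $c_k(y)=\int_OG_1(x,y)e_k(x)\,dx$, so $|c_k|\leq C$ there.

Propagation of smallness (see \cite{ARRV}) gives $\|e_k\|_{L^2(S)}\leq C\sigma_k^{2\alpha}$ for some $\alpha>0$. Take a ball $B(z,r)\subset W$ with $0$ on its boundary and $B(z,2r)\subset U_1$. In the three balls inequality for the radii $r$, $r+\eps$, $2r$, the exponent of the norm on the largest ball tends to zero with $\eps$. This follows from the Carleman estimate with a fixed radial weight, on placing the inner cutoff between the radii $r-\eps$ and $r$. Hence $\|c_k\|_{L^2(U')}\leq C\sigma_k^{-\alpha}$ on $U'=B(z,r+\eps)$, for small $\eps$. The series
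\begin{equation}
Tv=\sum_k\langle s,e_k\rangle_{L^2(O)}\,c_k
\end{equation}
converges and has the required properties.

Shrink $U$ so that there are $L_1$-harmonic coordinates $X_1$ on it, and so that $G_0-G_1$ is smooth on $\bar U\times\bar U$. Put $X_2=TX_1$. As $X_2=X_1$ on $W\cap U'$, these are $L_2$-harmonic coordinates near $0$. Define
\begin{equation}
F=G_0\ \text{ for }y\in W,\qquad F=G_2+T_y(G_0-G_1)\ \text{ for }x\in W.
\end{equation}
The two definitions agree where both apply. Use the coordinates $X_1$ for $x$ and $X_2$ for $y$. Theorem \ref{thm-cfku} then applies, and we take $\Psi=X_2^{-1}\circ X_1$.
\end{proof}

\paragraph{Continuation:} As in \cite{LaTaUh}, we label points by their Green functions. For $x\in R^+$, let $\iota(x)$ be the distribution $G(x,\cdot)|_{B^-}$. It depends continuously on $x$. If $\iota(x)=\iota(x')$, unique continuation for $L$ gives $G(x,\cdot)=G(x',\cdot)$ on $R^+\setminus\{x,x'\}$, and comparing the poles gives $x=x'$. In the same way, $\iota(x)\neq0$. We define $\tilde\iota$ likewise.

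Consider the points of $R^+$ near which there is a diffeomorphism $\Phi$ onto an open subset of $\tilde R^+$ with
\begin{equation}\label{match}
\tilde\iota\circ\Phi=\iota,\qquad\Phi^*\tilde A=A.
\end{equation}
They form an open set. By \eqref{green} it contains $B^-$, where $\Phi=Id$. Let $O$ be its component containing $B^-$. Since $\iota$ and $\tilde\iota$ are injective, the local maps fit together to an injective map $\Phi$ on $O$. Unique continuation in $y$, starting from $B^-$, gives
\begin{equation}\label{green2}
\tilde G(\Phi(x),\Phi(y))=G(x,y),\qquad x,y\in O.
\end{equation}

Suppose that $x_0\in R^+$ lies on a smooth hypersurface, one side $W$ of which is contained in $O$. Suppose also that $\Phi|_W$ extends to a diffeomorphism from a neighborhood of $x_0$ into $\tilde R^+$. Then $x_0\in O$. Indeed, by \eqref{green2} and Proposition \ref{prop-local}, the extension can be chosen so that $\Phi^*\tilde A=A$. For $s$ supported in $B^-$, the function $(\tilde Gs)\circ\Phi-Gs$ is then annihilated by $L$ near $x_0$, and it vanishes on $W$. It therefore vanishes on a fixed connected neighborhood of $x_0$, which gives \eqref{match}. In particular, $B^0\subset O$ and $\Phi=Id$ on $B^0$. By injectivity, $\Phi$ maps $O\cap R^\circ$ into $\tilde R^\circ$.

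Since $O$ is connected, every component of $O\cap R^\circ$ is adjacent to an open part of $B^0$. The functions $u$ and $\tilde u\circ\Phi$ are annihilated by $L$. By \eqref{algebra} and $\Lambda_g(f)=\Lambda_{\tilde g}(f)$, they have the same Cauchy data on $B^0$. They are therefore equal, and \eqref{isometry} gives
\begin{equation}\label{iso}
\Phi^*\tilde g=g,\qquad|d\tilde u|_{\tilde g}\circ\Phi=|du|_g\qquad\text{on }O\cap R^\circ.
\end{equation}

We claim that $O=R^+$. Otherwise there is a small convex geodesic ball $W\subset O$, with closure in $R^\circ$, and a point $x_0\in\pr W\setminus O$. By \eqref{iso}, $\Phi|_W$ is Lipschitz, so it has a limit $y_0\in\tilde M$ at $x_0$. We also get $d\tilde u(y_0)\neq0$, so $y_0\in\tilde R$. There are three cases.

If $y_0\in B^0$, then $\iota(x_0)=\tilde\iota(y_0)=\iota(y_0)$. This contradicts the injectivity of $\iota$.

If $y_0\in\pr\tilde M\setminus B^0$, then near $y_0$ the domain $\tilde R^+$ is Lipschitz, and $\tilde A$ is bounded and uniformly elliptic. For $s$ supported in $B^-$, the function $\tilde Gs$ is an $H^1$ solution near $y_0$ with zero boundary values. It therefore tends to zero at $y_0$. This gives $\iota(x_0)=0$, again a contradiction.

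Finally, suppose that $y_0\in\tilde R^\circ$, and take $z\in W$ close to $x_0$. The map $\exp_{\Phi(z)}\circ\, d\Phi_z\circ\exp_z^{-1}$ is a diffeomorphism near $x_0$, and it agrees with $\Phi$ on $W$. Hence $x_0\in O$, a contradiction. This proves the claim.

Exchanging the two manifolds, we see that $\Phi$ is an isometry of $R^\circ$ onto $\tilde R^\circ$. By \eqref{iso}, $\Phi$ and its inverse extend continuously to a homeomorphism of $R$ onto $\tilde R$. Its restriction to the boundary preserves lengths, so it is smooth by the Myers--Steenrod theorem. In boundary normal coordinates $\Phi(x',x_n)=(\Phi(x'),x_n)$, so $\Phi$ is smooth up to the boundary. \qed

\section{Proof of Theorem \ref{thm-runge}}\label{sec-runge}

In this section all charts are analytic. Primes on functions of $(x,\theta)$ denote derivatives in a periodic variable $\theta$, and $\langle\cdot\rangle$ is the mean in $\theta$. For a function
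\begin{equation}\label{wave}
W=he^{\varphi/h}V(x,\psi/h),
\end{equation}
we have $dW=e^{\varphi/h}Z$, where $Z=Vd\varphi+V'd\psi+h\,d_xV$. Moreover,
\begin{equation}\label{residual}
\begin{gathered}
\Delta_pW=h^{-1}e^{(p-1)\varphi/h}\,\mathcal E(x,\psi/h),\\
\mathcal E=(p-1)\,d\varphi\cdot J(Z)+d\psi\cdot J(Z)'+h\dv_xJ(Z).
\end{gathered}
\end{equation}
The model is due to Wolff \cite{Wo}; see also \cite[Lemma 3.1]{SaZh}. There is a smooth periodic function $w$, with $w^2+w'^2>0$, such that $e^{x_1}w(x_2)$ is $p$-harmonic in $\R^n$. Modulated versions of it, accurate to a finite order in $h$, were constructed for scalar weights in \cite{QXZZ}.

\paragraph{The cell equation:} Suppose that $\mathcal E=0$ and $Z\neq0$ at $h=0$, with $d\varphi$ and $d\psi$ independent. Put $\rho=|Z|_a$ and $\cA=D_\xi J(Z)$. Let $\cA_{11}$, $\cA_{12}$, $\cA_{22}$ be the entries of $\cA$ with respect to $d\varphi$, $d\psi$. Since $\cA Z=(p-1)J(Z)$, the equation reads
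\begin{equation}\label{cell}
\cA_{11}V+2\cA_{12}V'+\cA_{22}V''=0.
\end{equation}
It follows that $\cA(Z,Z)=\cA_{22}(V'^2-VV'')$ and $\cA(Z,Z')=-\cA_{12}(V'^2-VV'')$. Therefore
\begin{equation}\label{rho}
V'^2-VV''>0,\qquad\frac{\rho'}{\rho}=\frac{\cA(Z,Z')}{\cA(Z,Z)}=-\frac{\cA_{12}}{\cA_{22}}.
\end{equation}
Let $\tau_1,\tau_2$ be the vector fields in the span of $\nabla_g\varphi,\nabla_g\psi$ that are dual to $d\varphi,d\psi$. They do not depend on $\theta$. As $\cA\,d\varphi$ and $\cA\,d\psi$ lie in this span, we have
\begin{equation}\label{schur}
\cA\,d\varphi-\frac{\cA_{12}}{\cA_{22}}\cA\,d\psi=\sigma\tau_1,\qquad\sigma=\cA_{11}-\frac{\cA_{12}^2}{\cA_{22}}>0.
\end{equation}

\paragraph{Exponentially accurate waves:} The next lemma is the only place where analyticity is used.

\begin{lem}\label{lem-wave}
Let $g$ and $\varrho$ be real-analytic near $z$, with $\varrho(z)=0$ and $d\varrho(z)\neq0$. There are a neighborhood $U$ of $z$, analytic functions $\varphi,\psi$ near $\bar U$ with independent differentials, and, for small $h>0$, periodic profiles $V_h$ with the following properties.
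\begin{enumerate}
\item[(i)] $\varphi/\varrho$ is a positive function, $|\varphi|\leq1/2$, and $U$ is a flow box for $\tau_1$ over $U\cap\{\varphi=0\}$.
\item[(ii)] $V_h=V_0+hV_1+O(h^2)$ in $C^4$. Here $V_1\in C^6$, and $V_0$ is a smooth solution of \eqref{cell} with $Z\neq0$.
\item[(iii)] The function \eqref{wave} with $V=V_h$ satisfies $|\Delta_pW|\leq Ce^{-c/h}$ in $U$.
\end{enumerate}
The set $U$ contains a ball about $z$ whose radius can be kept fixed under small changes of $z$, and of $\varrho$ in the supremum norm on a complex neighborhood.
\end{lem}
\begin{proof}
Choose coordinates in which $z=0$, $g(0)=I$, and $x_1$ is a positive multiple of $\varrho$. We first solve $\mathcal E=0$ in formal power series in $(x,h)$, using a norm of the type introduced in \cite{BoKr} and \cite{Wa}. For small $r>0$, set $r_1=r^2$, $r_2=\dots=r_n=r$, $\mathbf r=(r_1,\dots,r_n)$ and $\eta=r^3$. For a series $b=\sum b_{\alpha k}(\theta)x^\alpha h^k$, let
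\begin{equation}
\|b\|_m=\sum_{\alpha,k}\|b_{\alpha k}\|_{C^m}\frac{\alpha!}{(|\alpha|+k)!}\,\mathbf r^\alpha\eta^k.
\end{equation}
We have
\begin{equation}
\binom{\alpha+\beta}{\alpha}\leq\binom{|\alpha|+|\beta|}{|\alpha|}\leq\binom{|\alpha|+|\beta|+k+l}{|\alpha|+k},
\end{equation}
so this defines a Banach algebra, once the $C^m$ norm is chosen to be submultiplicative. Let $\pr_1^{-1}$ denote integration in $x_1$ from $0$. Checking on monomials, we find that
\begin{equation}\label{small}
\|x_j\|_m\leq r,\qquad\|h\pr_jb\|_m\leq r\|b\|_m,\qquad\|\pr_1^{-1}\pr_jb\|_m\leq r\|b\|_m\ \ (j\geq2).
\end{equation}

We look for $y=(v,\mu_1,\mu_2)$, with $\mu_1,\mu_2$ independent of $\theta$, such that $\mathcal E=0$ for
\begin{equation}
V=w+v,\qquad\varphi=x_1+\pr_1^{-1}\mu_1,\qquad\psi=x_2+\pr_1^{-1}\mu_2.
\end{equation}
We measure $y$ in $\|\cdot\|_{10}$ and $\mathcal E$ in $\|\cdot\|_8$. The map $J$ is holomorphic near the compact set of points $(0,w\,dx_1+w'dx_2)$. Expanding it there and using \eqref{small}, we obtain
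\begin{equation}
\mathcal E=\mathcal Tv+\mathcal C(\mu_1w+\mu_2w')+\mathcal N(y).
\end{equation}
Here $\|\mathcal N(0)\|_8\leq Cr$, and $\mathcal N$ has Lipschitz constant at most $C(r+\eps)$ on a small ball of radius $\eps$. The linear operators act only in $\theta$. With $\cA$ evaluated at Wolff's solution, they are
\begin{equation}
\begin{aligned}
\mathcal Tv&=(p-1)(\cA_{11}v+\cA_{12}v')+(\cA_{12}v+\cA_{22}v')',\\
\mathcal Cv&=p\cA_{11}v+\cA_{12}v'+(\cA_{12}v)'.
\end{aligned}
\end{equation}
These operators also appear in \cite{QXZZ}. By \eqref{cell} and \eqref{rho}, $\mathcal T$ is symmetric for the measure $\rho^{-p}d\theta$, and its kernel is spanned by $w$ and $w'$. An integration by parts and \eqref{rho} give
\begin{equation}
\langle\rho^{-p}v\,\mathcal Cv\rangle=p\langle\rho^{-p}\sigma v^2\rangle>0\qquad\text{for }v\neq0.
\end{equation}
By the Fredholm alternative, the linear part of $\mathcal E$ has a bounded right inverse $\mathcal R:C^8\to C^{10}\times\R^2$. We let $\mathcal R$ act on each coefficient of a series. For small $r$, the contraction principle gives a solution of $y=-\mathcal R\mathcal N(y)$ with $\|y\|_{10}\leq Cr$. We now fix $r$.

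Let $\Omega=\{x\in\mathbb C^n:\sum|x_j|/r_j<1/2\}$. If $b=\sum_k b_k(x,\theta)h^k$, the multinomial theorem gives, for $x\in\Omega$,
\begin{equation}\label{gevrey}
\|b_k(x,\cdot)\|_{C^m}\leq\|b\|_m\,\eta^{-k}\sum_{l\geq0}\frac{(l+k)!}{l!}2^{-l}=2\|b\|_m\,k!\,(2/\eta)^k.
\end{equation}
Truncate $y$ after the term $h^\ell$, and denote the resulting functions by $V^\ell,\varphi^\ell,\psi^\ell,Z^\ell,\mathcal E^\ell$. Let $h$ be complex, with $|h|\leq\eta/(8\ell)$. By \eqref{small} and \eqref{gevrey}, $Z^\ell$ stays within $O(r)$ of $w\,dx_1+w'dx_2$ on $\Omega$. Hence $\mathcal E^\ell$ is holomorphic in $h$. By Cauchy's estimates in $x$, it is bounded on $\frac12\Omega$ independently of $\ell$. Its Taylor coefficients in $h$ vanish up to order $\ell$. For real $h>0$ we choose $\ell=\lfloor\eta/(8eh)\rfloor$, and the Schwarz lemma gives
\begin{equation}
|\mathcal E^\ell|\leq Ce^{-\ell}\leq C'e^{-3c/h},\qquad c=\eta/(24e).
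\end{equation}
On a neighborhood of $0$ where $(p-1)|\varphi^\ell|\leq c$, this and \eqref{residual} give (iii).

It remains to make the phases independent of $h$. Let $\varphi,\psi$ now be the terms of order zero in $\varphi^\ell,\psi^\ell$, and put
\begin{equation}
V_h(x,\theta)=e^{(\varphi^\ell-\varphi)/h}\,V^\ell\big(x,\theta+(\psi^\ell-\psi)/h\big).
\end{equation}
This does not change $W$. The expansion in (ii) follows from \eqref{gevrey}, and $V_0$ is smooth because it solves \eqref{cell}. Since $d\varphi,d\psi$ are close to $dx_1,dx_2$, we obtain (i) by shrinking the neighborhood. All choices depend only on bounds for the holomorphic extensions of the metric, the chart and their inverses. This gives the last assertion.
\end{proof}

\paragraph{Removing a piece of a source:} Let $N$ be a compact connected Riemannian manifold with nonempty boundary. Let $B\subset N^\circ$ be a closed coordinate ball near which the metric is analytic, and fix boundary values on $\pr N$. A \emph{hole} will be a compact smooth domain $H\subset B^\circ$. Let $\mathcal S(H)$ be the set of functions in $W^{1,p}(N)$ that have the given boundary values and are $p$-harmonic outside a compact subset of $H^\circ$.

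We write $H\to H'$ if every element of $\mathcal S(H)$ can be approximated by elements of $\mathcal S(H')$, uniformly outside any neighborhood of $B$. This relation is transitive, and it holds if $H\subset H'$.

\begin{prop}\label{prop-bump}
Let $U,\varphi$ be as in Lemma \ref{lem-wave}. If $H\cap U=\{\varphi\geq0\}\cap U$ and $H\setminus H'^\circ\subset U$, then $H\to H'$.
\end{prop}
\begin{proof}
The hypothesis still holds if $H'$ is shrunk slightly. It is therefore enough to approximate a given $u_0\in\mathcal S(H)$ by functions that are $p$-harmonic in $D=N^\circ\setminus H'$.

We claim that for every $\eta\in(0,1)$ there are functions $w_-\leq w_+$ in $W^{1,p}(D)$ and a set $E$, with $D\setminus H\subset E\subset D$, such that
\begin{gather}
w_-\leq u_0\leq w_+\ \text{on }\pr N,\qquad|w_\pm-u_0|\leq\eta\ \text{on }D\setminus H,\label{bar1}\\
\pm\Delta_pw_\pm\leq r_\pm+\dv X_\pm\ \text{in }D,\qquad\|r_\pm\|_{L^1}+\|X_\pm\|_{L^{p'}}\leq\eta.\label{bar2}
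\end{gather}
Here $p'=p/(p-1)$. Moreover, $X_\pm$ vanishes outside $E$, and $\|dw_\pm\|_{L^p(E)}\leq C_0$ with $C_0$ independent of $\eta$.

\emph{Step 1: the claim implies the proposition.} Let $u$ be $p$-harmonic in $D$, with $u=u_0$ on $\pr N$ and $u=w_-$ on $\pr H'$. Extend it to an element of $W^{1,p}(N)$. For $k\geq1$, the function $z_k=\min\{(u-w_+)_+,k\}$ belongs to $W_0^{1,p}(D)$. Put $y_k=\|dz_k\|_{L^p(E)}$. Testing \eqref{bar2} with $z_k$ gives
\begin{equation}
\int_D\big(J(du)-J(dw_+)\big)\cdot dz_k\leq\eta(k+y_k).
\end{equation}
The integrand is at least $c(|dw_+|+|dz_k|)^{p-2}|dz_k|^2$. The integral is therefore at least $cy_k^p$ if $p>2$. If $p<2$, H\"older's inequality shows that it is at least $cy_k^2(C_0+y_k)^{p-2}$. In both cases $y_k^p\leq Ck$, and $y_1\to0$ as $\eta\to0$.

We apply Poincar\'e's inequality on $N\setminus B$. It shows that $(u-w_+)_+\to0$ in measure there, and that the set where $u-w_+>k$ has measure at most $Ck^{1-p}$. The same argument applies to $w_--u$. Hence $u\to u_0$ in measure on $N\setminus B$, and $u$ stays bounded in $L^q(N\setminus B)$ for $0<q<p-1$. By Theorem \ref{thm-forward}, the convergence is locally uniform in $N^\circ\setminus B$. The comparison principle makes it uniform outside any neighborhood of $B$.

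\emph{Step 2: preparations.} We will choose a small $\eps>0$, then a large $T\geq1$, and finally a small $h$. Since $u_0$ is $C^1$ near $\pr H$, there is $v\in W^{1,p}(N)$ which is smooth near $H$, equals $u_0$ outside $B$, and satisfies $\|v-u_0\|_{C^1(N\setminus H)}\leq\eps$.

In $H\cap U$ we write $t=\varphi/h$, and we evaluate functions of $\theta$ at $\theta=\psi/h$. Let $\kappa_0:\R\to[0,1]$ be smooth, zero on $(-\infty,0]$ and one on $[1,\infty)$, and let $\dot\kappa_0$ be its derivative. Put $\kappa=\kappa_0(t-T)$ in $D\cap H$ and $\kappa=0$ in $D\setminus H$.

Each of our functions $w_\pm$ will differ from $v$ by a constant in $D\setminus H$. It will be $C^2$ where $t\geq1$, and its gradient will be bounded independently of $h$ on each layer $\{0\leq t\leq T'\}$. For small $h$, $u_0$ is $p$-harmonic near the support of $1-\kappa$, so
\begin{equation}\label{split}
\begin{gathered}
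\Delta_pw_\pm=\dv X_0+\kappa\Delta_pw_\pm+h^{-1}\dot\kappa_0(t-T)\,d\varphi\cdot\big(J(dw_\pm)-J(du_0)\big),\\
X_0=(1-\kappa)\big(J(dw_\pm)-J(du_0)\big).
\end{gathered}
\end{equation}
A layer has volume $O(h)$. Therefore
\begin{equation}
\limsup_{h\to0}\|X_0\|_{L^{p'}}\leq C\eps^{\min(1,p-1)},
\end{equation}
with $C$ independent of $\eps$. The set $E$ will be the union of $D\setminus H$ and one layer. It remains to deal with the last two terms of \eqref{split}. From now on, constants may depend on $\eps$ unless stated otherwise.

Let $y$ be a function for which $\delta=e^{-t}(|dy|+h|D^2y|)$ is small. By homogeneity and Taylor's formula,
\begin{equation}\label{taylor}
\Delta_p(W+y)=\Delta_pW+\dv\big(e^{(p-2)t}\cA_h\,dy\big)+O\big(h^{-1}e^{(p-1)t}\delta^2\big),
\end{equation}
where $\cA_h(x,\theta)=\cA+h\cA^{(1)}+O(h^2)$ in $C^2$.

\emph{Step 3: the case $p>2$.} Here we transport the voltage. Let $b$ solve $\tau_1b=0$, with $b=v$ on $\{\varphi=0\}$, and put $b_\pm=b\pm\eps(1-\varphi)$. Choose smooth functions $\chi_\pm(x,\theta)$, periodic in $\theta$, such that $\xi_\pm=db_\pm+\chi_\pm'\,d\psi$ satisfies
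\begin{equation}
\cA(d\psi,\xi_\pm)=c_\pm(x)\rho^{p-2}.
\end{equation}
This equation determines $\chi'_\pm$, and exactly one value of $c_\pm(x)$ gives $\langle\chi_\pm'\rangle=0$. Define
\begin{equation}
w_\pm=v\pm\eps\ \text{ in }D\setminus H,\qquad w_\pm=b_\pm+\kappa_0(t)(W+h\chi_\pm)\ \text{ in }D\cap H.
\end{equation}
These functions are continuous across $\pr H$, and $w_-\leq w_+$ for small $h$.

For $y=b_\pm+h\chi_\pm$, the linear term in \eqref{taylor} is
\begin{equation}
h^{-1}e^{(p-2)t}\big[(p-2)\cA(d\varphi,\xi_\pm)+\cA(d\psi,\xi_\pm)'+O(h)\big].
\end{equation}
By \eqref{rho} and \eqref{schur}, the terms containing $c_\pm$ cancel. The bracket thus equals
\begin{equation}
(p-2)\sigma\,\tau_1b_\pm+O(h)=\mp(p-2)\sigma\eps+O(h).
\end{equation}
The last term of \eqref{taylor} is $O(h^{-1}e^{(p-3)t})$, and $\Delta_pW=O(e^{-c/h})$. For large $T$ and small $h$, we conclude that $\pm\Delta_pw_\pm\leq-c_1/h$ where $t\geq T$, with $c_1>0$.

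The sum of the last two terms of \eqref{split}, multiplied by $\pm1$, is therefore at most $C_1/h$ for $T\leq t\leq T+1$, and at most $-c_1/h$ for $t\geq T+1$. Let $m(t)$ be the continuous function that vanishes for $t\leq T$, has slope $C_1$ on $[T,T+1]$, and then has slope $-c_1$ until it returns to zero, where it stays. The sum is then bounded above by
\begin{equation}
h^{-1}\dot m(t)=\dv\big(m(t)\tau_1\big)-m(t)\dv\tau_1.
\end{equation}
The function $m(t)$ is bounded and supported in a layer. This proves \eqref{bar2}.

\emph{Step 4: the case $p<2$.} Here we transport the current. Let $\omega(x)$ be a smooth solution of
\begin{equation}
\dv(\omega\tau_1)=0,\qquad|\omega-d\varphi\cdot J(du_0)|\leq\eps\ \text{ on }\{\varphi=0\}.
\end{equation}
Put $\zeta_0=\omega\rho^{2-p}/\big((2-p)\langle\rho^{2-p}\sigma\rangle\big)$. By \eqref{rho} and \eqref{schur},
\begin{equation}
Y_0:=\cA\big((2-p)\zeta_0\,d\varphi+\zeta_0'\,d\psi\big)=(2-p)\zeta_0\sigma\tau_1.
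\end{equation}
Thus $d\psi\cdot Y_0=0$ and $\langle Y_0\rangle=\omega\tau_1$.

For $y_1=he^{(2-p)t}(\zeta_0+h\zeta_1)$, we have $e^{(p-2)t}\cA_h\,dy_1=Y_0+hY_1+O(h^2)$, where
\begin{equation}
d\psi\cdot Y_1=\cA_{22}\rho^{2-p}(\rho^{p-2}\zeta_1)'+(\text{terms not involving }\zeta_1).
\end{equation}
The divergence of this field is $\dv_xY_0+(d\psi\cdot Y_1)'+O(h)$. The operator $\zeta\mapsto(\cA_{22}\rho^{2-p}(\rho^{p-2}\zeta)')'$ maps periodic functions onto periodic functions of mean zero, and $\langle\dv_xY_0\rangle=0$. We can therefore choose $\zeta_1\in C^3$ so that the divergence is $O(h)$. Define
\begin{equation}
w_\pm=v\ \text{ in }D\setminus H,\qquad w_\pm=v+\kappa_0(t)(W+y_1)\ \text{ in }D\cap H.
\end{equation}

Apply \eqref{taylor} with $y=v+y_1$, for which $\delta\leq Ce^{-(p-1)t}$. The linear term coming from $v$ is $O(h^{-1}e^{-(2-p)t})$. With $\beta=\min(p-1,2-p)$ we get, for $t\geq T$,
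\begin{equation}
|\Delta_pw_\pm|\leq C(h+h^{-1}e^{-\beta t}),\qquad J(dw_\pm)=J(dW)+Y_0+O(h+e^{-\beta t}).
\end{equation}
In particular, $\|\kappa\Delta_pw_\pm\|_{L^1}\leq C(h+e^{-\beta T})$. The last term of \eqref{split} equals
\begin{equation}\label{osc}
h^{-1}\dot\kappa_0(t-T)\big[e^{(p-1)t}\,d\varphi\cdot J(Z)+(d\varphi\cdot Y_0-\omega)\big],
\end{equation}
with $Z$ taken at $h=0$, plus an error. As $h\to0$, the $L^1$ norm of the error is at most $C_2\eps+Ce^{-\beta T}+o(1)$, where $C_2$ does not depend on $\eps$.

Both terms in the bracket have mean zero in $\theta$. For the first one this follows from $\mathcal E=0$ at $h=0$. So \eqref{osc} is a sum of two terms of the form $h^{-1}m(t)q'(x,\theta)$, with $q$ periodic and $m$ supported in $[T,T+1]$. Since $\tau_2\varphi=0$ and $\tau_2\psi=1$,
\begin{equation}
h^{-1}m(t)q'=\dv\big(m(t)q\tau_2\big)-m(t)\dv_x(q\tau_2).
\end{equation}
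The field $m(t)q\tau_2$ and the last term are bounded and supported in a layer. This proves \eqref{bar2}, and with it the claim.
\end{proof}

It is essential that the size of $U$ depends neither on $u_0$ nor on the accuracy of the approximation. This allows us to iterate.

\begin{prop}\label{prop-ball}
If $H'\subset H\subset B^\circ$ are closed coordinate balls concentric with $B$, then $H\to H'$.
\end{prop}
\begin{proof}
Let the center be $0$, and fix $r$ between the radii of $H'$ and $H$, endpoints included. Let $\delta$ be a radius given by Lemma \ref{lem-wave} which works for all functions $\varrho$ close to $r^2-|x|^2$, at all their zeros in $B$. Take a partition of unity $\beta_1,\dots,\beta_m$ on $B$ whose supports have diameter less than $\delta/2$. Choose polynomials $\chi_i$ within $1/(4m)$ of $\beta_i-1/(2m)$ on $B$. Then $\sum\chi_i\geq1/4$, and $\chi_i<0$ off the support of $\beta_i$.

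For a small $\eps>0$ and any $r'$ close to $r$, put
\begin{equation}
\varrho_j=r'^2-|x|^2-\eps(\chi_1+\dots+\chi_j),\qquad H_j=\{x\in B:\varrho_j\geq0\}.
\end{equation}
The set $H_{j-1}\setminus H_j^\circ=\{0\leq\varrho_{j-1}\leq\eps\chi_j\}$ has diameter less than $\delta/2$, and it lies within $O(\eps)$ of $\pr H_{j-1}$. Proposition \ref{prop-bump} gives $H_{j-1}\to H_j$. Hence
\begin{equation}
\{|x|^2\leq r'^2\}\to\{|x|^2\leq r'^2-\eps/4\},
\end{equation}
with the same $\eps$ for all $r'$ near $r$. By compactness, finitely many such steps lead from $H$ to $H'$.
\end{proof}

\paragraph{Pushing the sources out:} Let $K$ and $v$ be as in Theorem \ref{thm-runge}. In the ambient analytic manifold, enlarge $M$ to a smooth compact domain $M_1$ by pushing its boundary outward over a small disc whose closure lies in $\Gamma\setminus K$. Then $M_1^\circ\setminus K$ is connected. Extend $v$ by zero, and let $s=-\Delta_pv\in W^{-1,p'}(M_1)$.

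By monotonicity, the solution in $W_0^{1,p}(M_1)$ depends continuously on the source in $W^{-1,p'}(M_1)$. If converging sources are uniformly bounded in a fixed neighborhood of $K$, Theorem \ref{thm-forward} shows that the solutions also converge in $C^1$ near $K$. We use this twice. First, we mollify $s$ away from $K$, so that it becomes a bounded function, still zero almost everywhere on $K$. Second, by Vitali's covering theorem, we restrict $s$ to a finite disjoint union of closed coordinate balls that nearly exhausts $M_1^\circ\setminus K$ in measure. We may thus assume that $v$ is $p$-harmonic outside these balls.

We now move the balls one at a time, as one moves poles in the proof of Runge's classical theorem. Enlarge all the balls slightly and select one of them. Let $N$ be $M_1$ with the interiors of the others removed. The set $N^\circ\setminus K$ is connected. It therefore contains a finite chain of closed coordinate balls which starts with the selected one and ends with a ball in $M_1^\circ\setminus M$, and in which the center of each ball is interior to the next one. By Proposition \ref{prop-ball}, a source in one ball of the chain can be replaced by a source in a concentric ball so small that it lies inside the next. This changes the solution arbitrarily little near $K$, and it does not change the values on $\pr N$.

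After all the balls have been moved, we have a function $u\in W^{1,p}_0(M_1)$ which is $p$-harmonic outside a compact subset of $M_1^\circ\setminus M$. It is as close to $v$ as we wish, uniformly on a fixed neighborhood of $K$. By Theorem \ref{thm-forward}, $du$ is then close to $dv$ on $K$. The trace of $u$ on $\pr M$ is of class $C^{1,\beta}$ and has compact support in $\Gamma\setminus K$. We approximate it in $C^{1,\beta/2}$ by elements of $C_c^\infty(\Gamma\setminus K)$, and the proof is complete. \qed

\section{Proof of Theorem \ref{thm-main}}\label{sec-main}

Let $\mathcal U$ be the set of transparent metrics.

\paragraph{Openness:} If \eqref{transparent} holds, then $\{o\}\cup(K_i\cap K_j)$ is contained in a compact connected set on which $du_i$ and $du_j$ do not vanish. For fixed boundary data, the solutions depend continuously in $C^1(M)$ on $g\in C^1$. So \eqref{transparent} also holds for all nearby metrics.

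\paragraph{Density:} Let $g$ be real-analytic. For $x\in M$, take a smooth function $v$ that vanishes on $\pr M$ and has $dv(x)\neq0$, and apply Theorem \ref{thm-runge} with $K=\{x\}$. We get a solution $v_x$ with $dv_x(x)\neq0$. If $x\in\pr M$, it vanishes on $\pr M$ near $x$.

Choose a small closed coordinate ball or half-ball $V_x$ centered at $x$. We require that $M^\circ\setminus V_x$ be connected, that $\Gamma\not\subset V_x$, and that, near $V_x$, the function $v_x$ be smooth, have no critical points and vanish on $\pr M$. Let $K_x$ be the concentric ball or half-ball of half the radius. Select points $x_1,\dots,x_m$ such that the relative interiors of the sets $K_i=K_{x_i}$ cover $M$, and put $V_i=V_{x_i}$.

Each compact set $K_i\cap K_j$ meets only finitely many components of the relative interior of $V_i\cap V_j$. Fix $o\in\Gamma$. Let $C$ be a smooth embedded arc which leaves $o$ transversally to the boundary, otherwise lies in $M^\circ$, and visits all these components, for all $i,j$.

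For each $i$ there is a smooth function $w_i$ on $M$ which vanishes on $\pr M$, equals $v_{x_i}$ near $V_i$, and has no critical points on $C$. To obtain it, take any extension with the first two properties and with nonzero normal derivative at $o$. Then perturb it generically away from $V_i\cup\pr M$. This removes the critical points from $C$, because $C$ has dimension $1<n$.

The function $\Delta_pw_i$ is bounded near $V_i\cup C$ and vanishes almost everywhere on this set. Since $n\geq3$, the set $M^\circ\setminus(V_i\cup C)$ is connected. Theorem \ref{thm-runge} gives a solution $u_i$, with data in $C_c^\infty(\Gamma)$, which has no critical points on $V_i\cup C$. By the choice of $C$, these solutions satisfy \eqref{transparent}.

So $\mathcal U$ contains all real-analytic metrics. These are dense in the $C^\infty$ topology. Indeed, by the theorems of Whitney, Morrey and Grauert, the double of $M$ has an analytic structure, and analytic metrics on it are dense among smooth ones.

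\paragraph{Uniqueness:} Let $g\in\mathcal U$ and $\Lambda_g=\Lambda_{\tilde g}$. Apply Theorem \ref{thm-noncritical} to each $u_i$ at the point $o$. We get isometries $\Phi_i:R_i\to\tilde R_i$ between relatively open subsets of $M$ and $\tilde M$, and $K_i\subset R_i$ by \eqref{transparent}.

Each $\Phi_i$ is the identity on $\Gamma$ near $o$. It is therefore the identity in boundary normal coordinates near $o$, so all the $\Phi_i$ agree there. Two isometries that agree on an open set agree on the whole component of their common domain that contains it. By \eqref{transparent}, $\Phi_i=\Phi_j$ on $K_i\cap K_j$.

We can thus define $\Phi:M\to\tilde M$ by $\Phi=\Phi_i$ on $K_i$. It is a local isometry and a local homeomorphism between compact connected manifolds, and hence a covering map. If $x\in K_i$ and $\Phi(x)=o$, then $\Phi_i(x)=\Phi_i(o)$, so $x=o$. The covering has one sheet, and $\Phi$ is an isometry.

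Finally, for any $z\in\Gamma$ we can choose $f\in C_c^\infty(\Gamma)$ with $df(z)\neq0$. Theorem \ref{thm-noncritical}, applied at $z$, shows that $g$ and $\tilde g$ induce the same metric on $\Gamma$ near $z$. Therefore $\Phi|_\Gamma$ and the inclusion are both local isometries from $\Gamma$ into $\pr\tilde M$. They agree near $o$ and $\Gamma$ is connected, so $\Phi|_\Gamma=Id$. \qed

\end{document}
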